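\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{Critical points of eigenfunctions of rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
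Yau asked how the number of critical points of a Laplace eigenfunction grows with its eigenvalue $\lm^2$. On a surface the expected order is $\lm^2$, while the best general lower bound has order $\lm$. We obtain the expected order for every rational polygon: in any Dirichlet or Neumann eigenbasis, all but an arbitrarily small proportion of the eigenfunctions have $\gg\lm^2$ local extrema in a given open set. The proof combines the higher integrability of determinants with an approximation of eigenfunctions of translation surfaces by functions bounded in $L^4$. The approximation also gives a uniform lower bound for $L^1$-norms and equidistribution on all measurable sets, with an exceptional set of the same kind.
\end{abstract}

\maketitle

\section{Introduction}

Problem 76 on Yau's list \cite{Yau} asks how the number of critical points of a Laplace eigenfunction grows with the eigenvalue $\lm^2$. On a surface one expects about one critical point per square wavelength, so a total of order $\lm^2$, as is the case for random waves \cite{CMW}. Jakobson and Nadirashvili \cite{JN} found a torus on which the number stays bounded along a sequence. Recently Gu and Yau \cite{GY} showed that a closed orientable surface admitting such a sequence is a torus with a Killing field. Xie, Yau and Zhang \cite{XYZ} then proved a lower bound of order $\lm$ on every closed surface other than a non-flat torus with infinite isometry group. Their exponent is sharp for individual eigenfunctions, so in general the order $\lm^2$ can be asked only of typical ones. We establish it here for rational polygons. These include the regular polygons and the L-shaped membrane, for which no explicit eigenbasis is available outside a few integrable cases.

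By a polygon we mean a bounded connected open set $\Om\subset\R^2$ whose boundary consists of finitely many disjoint simple closed polygonal curves. It is \emph{rational} if the linear parts of the reflections in its sides generate a finite group. For simply connected $\Om$ this says that the angles are rational multiples of $\pi$. An \emph{eigenbasis} is a real orthonormal basis $\{u_j\}$ of Dirichlet, or of Neumann, eigenfunctions, ordered by their eigenvalues $\lm_j^2$. For a real solution of
\begin{equation}\label{helm}
\Delta u+\lm^2u=0
\end{equation}
on an open set $U$, and for $t>0$, let $N_U(u,t)$ be the number of compact connected components of $\{x\in U: u(x)^2\geq t\}$. Almost every $t$ is a regular value of $u^2$. For such $t$ each of these components contains a local extremum of $u$, and the extrema so obtained lie in distinct components of the critical set. Our lower bounds are for $N_U$, so a curve of critical points is never counted more than once.

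The argument has three steps: a local criterion for $N_U$ to be large, a non-concentration theorem for eigenfunctions, and the exclusion of plane waves by symmetry. We state the results in this order. After some geometric preparation in Section 2, we study in Section 3 the stress tensor
\[
S(u)=\lm^{-2}\,\nabla u\otimes\nabla u+\tfrac12\left(u^2-\lm^{-2}|\nabla u|^2\right)I .
\]
A plane wave has $N_U=0$, and the mean of its stress tensor has rank one. The criterion says that rank two is enough, provided the mass does not concentrate.

\begin{theorem}\label{thm-soft}
Let $D\subset\R^2$ be a disc and let $d>0$. There is an $\eps=\eps(D,d)>0$ with the following property. Let $u_j$ and $w_j$ be real solutions of \eqref{helm} on $D$ with $\lm=\lm_j\to\infty$ and $\|u_j\|_2\leq1$. Suppose that
\begin{itemize}
\item[(i)] $S(u_j)$ converges in distributions to a constant matrix $S_0$ with $\det S_0\geq d$;
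\item[(ii)] $\|u_j-w_j\|_2\leq\eps$ and $\sup_j\|w_j\|_4<\infty$.
\end{itemize}
Then there is a $c>0$ such that $\int_c^{1/c}N_D(u_j,t)\dd t\geq c\lm_j^2$ for all large $j$.
\end{theorem}

The general $L^4$-bound for eigenfunctions of polygons is $\|u_j\|_4\ll\lm_j^{1/8}$ \cite{BFM}, which is far from giving (ii). In Section 4 we pass to a translation surface and expand eigenfunctions in beams of length about $\lm^{1/3}$ and width about $\lm^{-1/3}$. Most such beams miss the singular points, and each one covers a fixed proportion of the surface. This leads to

\begin{theorem}\label{thm-approx}
Let $M$ be a compact translation surface, $M^\circ$ the complement of its singular and marked points, and $\{u_j\}$ a real orthonormal basis of eigenfunctions. For every $\eps>0$ there are a constant $C$ and a set of indices of lower density at least $1-\eps$, such that for each $j$ in this set there is a real $w_j\in C_c^\infty(M^\circ)$ with
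\begin{equation}\label{approx}
\|u_j-w_j\|_2\leq\eps,\qquad \|w_j\|_4\leq C,\qquad \|(\Delta+\lm_j^2)w_j\|_2\leq C\lm_j^{2/3}.
\end{equation}
\end{theorem}

Marklof and Rudnick \cite{MR} proved that almost all eigenfunctions of a rational polygon equidistribute on sets whose boundary has measure zero. This still allows each of them to live on a set of vanishing area. Theorem \ref{thm-approx} rules that out. It gives the property called $L^\infty$ quantum ergodicity on the base in \cite{Ze}, with density $1-\delta$ in place of $1$.

\begin{corollary}\label{cor-L1}
Let $\{u_j\}$ be an eigenbasis of a rational polygon $\Om$ and let $\delta>0$. There is a set of indices of lower density at least $1-\delta$ along which $\|u_j\|_1\gg1$, and along which $\int_Au_j^2\to|A|/|\Om|$ for every measurable $A\subset\Om$.
\end{corollary}

In Section 5 we use the reflections of $\Om$ to verify condition (i), and we arrive at the main result.

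\begin{theorem}\label{thm-main}
Let $\{u_j\}$ be a Dirichlet or Neumann eigenbasis of a rational polygon $\Om$, let $U$ be a non-empty open set with $\overline U\subset\Om$, and let $\delta>0$. There is a $c>0$ such that
\[
\int_c^{1/c}N_U(u_j,t)\dd t\ \geq\ c\,\lm_j^2
\]
for all $j$ in a set of lower density at least $1-\delta$. In particular each of these $u_j$ has at least $c^2\lm_j^2$ local extrema in $U$.
\end{theorem}

\begin{remark}\

\noindent(a). The order is exact, since $\int_0^\infty N_U(u_j,t)\dd t\ll\lm_j^2$ for every $j$; see \eqref{upper}. The square shows that one cannot take $\delta=0$.

\noindent(b). By Weyl's law $\lm_j^2\asymp j$. Hence if $\omega(j)\to\infty$, however slowly, then $u_j$ has at least $j/\omega(j)$ local extrema in $U$ for all $j$ in a set of density one.

\noindent(c). The constant $c$ is not effective. We do not treat individual irrational polygons, for which we have no substitute for Lemma \ref{lem-embed}.
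\end{remark}

Section 6 contains examples that delimit these statements, and an application to generic polygons.

Earlier work on critical points in polygons, such as \cite{JM}, is mostly concerned with low eigenvalues. We know of no previous superlinear bound for typical eigenfunctions of a non-integrable polygon. Several of our tools are adapted from elsewhere. Proposition \ref{prop-count} is a local form of an identity of Gu and Yau \cite[Proposition 2.2]{GY}, who attribute a version for Morse eigenfunctions to Zelditch. On flat tori that identity is combined with an $L^4$-bound in \cite[Section 3.2]{XYZ} to get a bound of order $\lm$, and holomorphic limits like the one in Section 5 also appear in \cite{XYZ}. Section 3 follows M\"uller's argument for the higher integrability of Jacobians \cite{Mu}; see \cite{Se} for determinants of divergence-free tensors. Quasimodes along strips of rational polygons were constructed in \cite{BS,FU}. The comparison of two traces in Section 4 is in the manner of Landau \cite{La}, and the fourth moment is estimated as by Zygmund \cite{Zy}, Fefferman \cite{Fe} and C\'ordoba \cite{Co}.

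\section{Geometric preliminaries}

\subsection{Unfolding}\label{sec-unfold}
A compact translation surface $M$ is a connected surface obtained by gluing the sides of finitely many polygons in pairs by translations. Let $V$ be the image of the vertices and $M^\circ=M\setminus V$. Constant vector fields are well defined on $M^\circ$. The Laplacian is the self-adjoint operator associated with $\int|\nabla f|^2$ on $H^1(M)$, and its domain contains $C_c^\infty(M^\circ)$. Dirichlet--Neumann bracketing gives Weyl's law
\[
\#\{j:\lm_j\leq\Lm\}\sim|M|\Lm^2/4\pi .
\]

Let $\Om$ be a rational polygon. Its group $\Gamma$ is dihedral of order $2m$ with $m\geq2$. Gluing the copies $\gamma\Om$, $\gamma\in\Gamma$, according to the reflections gives a translation surface $M\supset\Om$ of area $2m|\Om|$ \cite{ZK}. An eigenfunction $u$ of $\Om$ extends to an eigenfunction of $M$. On $\gamma\Om$ the extension is $\det(\gamma)\,u\circ\gamma^{-1}$ in the Dirichlet case and $u\circ\gamma^{-1}$ in the Neumann case. After division by $\sqrt{2m}$, an eigenbasis of $\Om$ becomes part of an orthonormal eigenbasis of $M$, and this part has density $1/2m$ by Weyl's law. Therefore Theorem \ref{thm-approx} implies the same statement for the extended eigenfunctions of $\Om$, with density measured among these.

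\subsection{Embedded rectangles}
Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=e_{\theta+\pi/2}$. For $0<b\leq T$ let
\[
R_\theta=\{v\in\R^2:\ |v\cdot e_\theta|<T,\ |v\cdot e_\theta^\perp|<b\}.
\]
For $x\in M^\circ$ we write $x+v$ for the endpoint of the straight segment from $x$ with vector $v$, provided that it avoids $V$. We say that $R_\theta$ \emph{embeds at} $x$ if $v\mapsto x+v$ is defined and injective on $R_\theta$. This map is then a translation chart.

\begin{lemma}\label{lem-embed}
The set of $(x,\theta)\in M\times[0,2\pi)$ for which $R_\theta$ does not embed at $x$ has measure $O_M(Tb)$.
\end{lemma}

\begin{proof}
If the map is not defined on $R_\theta$, then $x$ is the endpoint of a segment issuing from $V$ with vector in $R_\theta$. For each $\theta$ these points fill an area $O(Tb)$.

If the map is defined but $x+v=x+v'$ with $v\neq v'$, then $M$ has a closed geodesic with vector $v'-v\in2R_\theta$. In genus at least two the geodesic lies in a maximal cylinder, whose boundary contains a parallel saddle connection of no greater length. In genus one $v'-v$ is a non-zero lattice vector. So $2R_\theta$ meets the set $\Sigma$ of saddle connection vectors, respectively of non-zero lattice vectors. By Masur's theorem \cite{Ma} in the first case, and trivially in the second, $\Sigma$ has $O(r^2)$ elements of length at most $r$. A given $\sigma$ lies in $2R_\theta$ for a set of $\theta$ of measure $O(b/|\sigma|)$. Summing over $\sigma\in\Sigma$ with $|\sigma|\leq3T$ gives $O(Tb)$.
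\end{proof}

\subsection{The count of extrema}
For a real solution $u$ of \eqref{helm} put
\[
E=u^2+\lm^{-2}|\nabla u|^2,\qquad F(u)=\lm^{-1}\nabla E,\qquad [u]^2=E+\lm^{-4}|\nabla^2u|^2 .
\]
Then $|F(u)|\ll\sqrt E\,[u]$. Let $D(x,r)$ denote a disc. If $u$ is a solution on $D(x,2r)$ and $\lm r\geq1$, then
\begin{equation}\label{interior}
\int_{D(x,r)}[u]^2\ll\int_{D(x,2r)}u^2,\qquad \sup_{D(x,r)}[u]^2\ll\frac{\lm}{r}\int_{D(x,2r)}u^2 .
\end{equation}
The first bound is Caccioppoli's inequality for $u$ and its derivatives. For the second, apply to $u$ and its derivatives the mean value formula
\[
u(y)\int_{|v|<r/2}J_0(\lm|v|)^2\dd v=\int_{|v|<r/2}u(y+v)J_0(\lm|v|)\dd v
\]
and Cauchy--Schwarz, noting that the integral on the left is $\gg r/\lm$.

For a symmetric $2\times2$ matrix $H$ let $\cof H=(\tr H)I-H$, so that $H\cof H=(\det H)I$. When $\lm=1$ and $H=\nabla^2u$ we have $\tr H=-u$ and
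\begin{equation}\label{cof}
\nabla E=-2(\cof H)\nabla u,\qquad \Delta E=-4\det H,\qquad \nabla E\cdot\nabla|\nabla u|^2=-4|\nabla u|^2\det H .
\end{equation}

\begin{proposition}\label{prop-count}
Let $u\not\equiv0$ be a real solution of \eqref{helm} near the closure of an open square $Q$, and let $0\leq\psi\in C_c^\infty(0,\infty)$. Then
\[
\lm^2\int_Q\frac{\psi(E)}{E}\,|F(u)|^2\ \leq\ 4\pi\int_0^\infty\psi(t)N_Q(u,t)\dd t+O_\psi\Big(1+\lm\int_{\partial Q}[u]^2\Big).
\]
\end{proposition}

\begin{proof}
By scaling we may take $\lm=1$. Let $\Psi$ be a primitive of $\psi$. The vector field
\[
X=\frac{\Psi(E)-\Psi(u^2)}{|\nabla u|^2}\,\nabla E=\Big(\int_0^1\psi(u^2+s|\nabla u|^2)\dd s\Big)\nabla E
\]
is smooth, and $|X|\ll[u]^2$. The critical set of $u$ has measure zero by analyticity. Away from it $\nabla E/|\nabla u|^2$ is divergence-free, by \eqref{cof}. Let $\tau$ be a unit tangent to the level curve $u^2=t$, and let $k$ be its curvature as the boundary of $\{u^2\geq t\}$. Then
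\begin{equation}\label{curv}
k\,|\nabla(u^2)|=-2u\,\tau\cdot H\tau=\frac{\nabla(u^2)\cdot\nabla E}{2|\nabla u|^2}.
\end{equation}
Hence, almost everywhere,
\[
\dv X=\psi(E)\frac{|\nabla E|^2}{|\nabla u|^2}-2\psi(u^2)\,k\,|\nabla(u^2)| .
\]
Since $|\nabla u|^2\leq E$, the divergence theorem and the coarea formula give
\[
\int_Q\frac{\psi(E)}E|\nabla E|^2\leq2\int_0^\infty\psi(t)\int_{Q\cap\{u^2=t\}}k\dd s\dd t+O\Big(\int_{\partial Q}[u]^2\Big).
\]

For almost every $t$ the set $\overline Q\cap\{u^2\geq t\}$ is a compact planar surface with corners, and all its interior angles are less than $\pi$. By Gauss--Bonnet, $\int k\dd s$ is at most $2\pi$ times its Euler characteristic, so at most $2\pi$ times its number of components. This number is at most
\[
N_Q(u,t)+1+\#\{x\in\partial Q:u(x)^2=t\}.
\]
The integral of the last term over $t$ is at most $\int_{\partial Q}|\nabla(u^2)|\ll\int_{\partial Q}[u]^2$.
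\end{proof}

In the other direction, each component counted by $N_U(u,t)$ has a closed boundary curve, on which $\int|k|\dd s\geq2\pi$. For a normalised eigenfunction and $\overline U\subset\Om$, it follows from \eqref{curv} and \eqref{interior} that
\begin{equation}\label{upper}
\int_0^\infty N_U(u,t)\dd t\leq\frac1\pi\int_U|u|\,|\nabla^2u|\ll\lm^2 .
\end{equation}
Bounds of this kind are due to Polterovich and Sodin \cite{PS}.

\section{Soft lower bounds}

By Proposition \ref{prop-count} we must show that $F(u_j)$ does not tend to zero in measure. We first express its $L^2$-norm through the stress tensor. We then show that this norm is stable under small changes of $u_j$ in $L^2$, and that for solutions bounded in $L^4$ it cannot be carried by small sets.

\subsection{The stress tensor}
Equation \eqref{helm} and the definition of $S(u)$ give
\[
\dv S(u)=0,\qquad\tr S(u)=u^2,\qquad\det S(u)=\tfrac14\left(u^4-\lm^{-4}|\nabla u|^4\right).
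\]

\begin{lemma}\label{lem-identity}
There is a smooth vector field $Z$ with $|Z|\ll[u]^4$ such that
\[
|F(u)|^2=8\det S(u)+\lm^{-1}\dv Z .
\]
\end{lemma}

\begin{proof}
Take $\lm=1$. Since $\nabla E=2(u\nabla u+H\nabla u)$ and $H^2=-uH-(\det H)I$,
\[
|\nabla E|^2=4u\,\nabla u\cdot H\nabla u+4u^2|\nabla u|^2-4|\nabla u|^2\det H .
\]
Direct differentiation and \eqref{cof} give
\begin{align*}
\dv(uE\nabla u)&=|\nabla u|^4-u^4+2u^2|\nabla u|^2+2u\,\nabla u\cdot H\nabla u,\\
\dv(|\nabla u|^2\nabla E)&=-8|\nabla u|^2\det H .
\end{align*}
So we may take $Z=2uE\nabla u+\frac12|\nabla u|^2\nabla E$.
\end{proof}

Let $S$ be a symmetric divergence-free matrix field, smooth on a closed disc or square. Then $\cof S=\nabla^2\varphi$ for some function $\varphi$. We write $G_S=\nabla\varphi$, normalised to have mean zero. The map $S\mapsto G_S$ is linear, and the Sobolev--Poincar\'e inequality in the plane gives
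\begin{equation}\label{sobolev}
\|G_S\|_2\ll\|S\|_1 .
\end{equation}
With subscripts on $\varphi$ and $\chi$ denoting derivatives, we have
\[
\det\nabla^2\varphi=\partial_1\partial_2(\varphi_1\varphi_2)-\tfrac12\partial_2^2(\varphi_1^2)-\tfrac12\partial_1^2(\varphi_2^2).
\]
So for a test function $\chi$ supported in the interior,
\begin{equation}\label{weakdet}
\int\chi\det S=\cQ_\chi(G_S),\qquad
\cQ_\chi(G):=\int\left(\chi_{12}G_1G_2-\tfrac12\chi_{22}G_1^2-\tfrac12\chi_{11}G_2^2\right).
\end{equation}
The quadratic form $\cQ_\chi$ is continuous on $L^2$. By Lemma \ref{lem-identity},
\begin{equation}\label{key}
\int\chi|F(u)|^2=8\cQ_\chi(G_{S(u)})+O\Big(\lm^{-1}\int|\nabla\chi|\,[u]^4\Big).
\end{equation}

\subsection{Higher integrability}
We write $\av_Af$ for the mean of $f$ over $A$.

\begin{lemma}\label{lem-reverse}
If $u$ is a real solution on $D(x,4r)$ and $\lm r\geq1$, then
\[
\av_{D(x,r)}|F(u)|^2\ll\Big(\av_{D(x,4r)}u^2\Big)^2,
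\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
By scaling, let $r=1$ and $\int_{D(x,4)}u^2=1$. Apply \eqref{key} on $D(x,2)$, with $\chi\geq0$ equal to $1$ on $D(x,1)$. By \eqref{interior} we have $\int[u]^2\ll1$ and $\sup\,[u]^2\ll\lm$ on $D(x,2)$. So the error term is $O(1)$, and so is the main term by \eqref{sobolev}.
\end{proof}

Now fix the disc $D$, and a square $Q$ whose concentric dilate $20Q$ lies in $D$. For the rest of this section $\lm$ is large, and implied constants depend only on $D$ and $Q$.

\begin{lemma}\label{lem-UI}
Let $u$ and $w$ be real solutions of \eqref{helm} on $D$. Then
\begin{equation}\label{stable}
\|F(u)-F(w)\|_{L^2(Q)}\ll\|u-w\|_{L^2(D)}\,\|u+w\|_{L^2(D)} .
\end{equation}
Moreover, if $w$ ranges over a bounded subset of $L^4(D)$, with $\lm$ allowed to vary, then the functions $|F(w)|^2$ are uniformly integrable on $Q$.
\end{lemma}

\begin{proof}
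The map $F$ is quadratic on the space of solutions, and Lemma \ref{lem-reverse} gives $\|F(u)\|_{L^2(Q)}\ll\|u\|_{L^2(D)}^2$. By polarisation the associated symmetric bilinear map is bounded. Evaluating it at $(u-w,u+w)$ gives \eqref{stable}.

Put $f=|F(w)|^2$, and let $f^*$ be its maximal function over the dyadic subsquares of $Q$. Let $h$ be the Hardy--Littlewood maximal function of $w^2\mathbf 1_D$. If a dyadic subsquare of side $s$ contains $x$, then the mean of $f$ over it is $O(h(x)^2)$. For $\lm s\geq1$ this follows from Lemma \ref{lem-reverse} with $r=2s$. For $\lm s<1$ it follows from the second bound in \eqref{interior} with $r=2/\lm$. Thus $f^*\ll h^2$, and the maximal theorem in $L^2$ gives $\int_Qf^*\ll\|w\|_4^4$. In particular $t_0:=\av_Qf\ll\|w\|_4^4$.

We conclude as in \cite{St}. For $t\geq t_0$ the Calder\'on--Zygmund decomposition gives
\[
\int_{Q\cap\{f>t\}}f\leq4t\,|\{f^*>t\}| .
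\]
Integrating against $\mathrm dt/t$, we get $\int_Qf\log^+(f/t_0)\leq4\int_Qf^*\ll\|w\|_4^4$. This implies uniform integrability.
\end{proof}

\subsection{Proof of Theorem \ref{thm-soft}}
Let $\eps\leq1$ and suppose that the conclusion fails. After passing to a subsequence, $\int\psi(t)N_D(u_j,t)\dd t=o(\lm_j^2)$ for every $\psi\in C_c^\infty(0,\infty)$.

By \eqref{interior} and averaging, there are concentric squares $Q\subset Q_j\subset2Q$ such that $\int_{\partial Q_j}[u_j]^2\ll1$. Let $E_j$ be the energy $E$ of $u_j$. Proposition \ref{prop-count} on $Q_j$ shows that
\[
\int_Q\frac{\psi(E_j)}{E_j}|F(u_j)|^2\to0
\]
for every such $\psi\geq0$. Fix $\eta,K>0$. On the subset of $Q$ where $|F(u_j)|\geq\eta$ and $[u_j]\leq K$ we have $\eta^2K^{-2}\ll E_j\leq K^2$, so the measure of this subset tends to zero. The subset where $[u_j]>K$ has measure $O(K^{-2})$. Hence $F(u_j)\to0$ in measure on $Q$.

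By Lemma \ref{lem-UI}, the integral of $|F(w_j)|^2$ over $Q\cap\{|F(u_j)|>\eps\}$ therefore tends to zero. On the rest of $Q$ we use \eqref{stable}, and obtain
\begin{equation}\label{small}
\limsup_j\int_Q|F(w_j)|^2\ll\eps^2 .
\end{equation}
The implied constant here does not depend on $\sup_j\|w_j\|_4$.

For a lower bound, fix $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$ and $\int\chi\geq|Q|/2$, and form the fields $G_S$ on $Q$. By \eqref{interior} with $r=1/\lm_j$, the functions $[w_j]$ are bounded in $L^4(Q)$. So the error term in \eqref{key} for $w_j$ tends to zero. Also $G_{S(w_j)}$ is bounded in $H^1(Q)$, and we may assume that it converges in $L^2(Q)$ to some $G$.

By \eqref{sobolev} the fields $G_{S(u_j)}$ have $L^2$-norm $O(1)$. They have mean zero, so by (i) they converge weakly to $G_{S_0}$. Further,
\[
\|G_{S(w_j)}-G_{S(u_j)}\|_2\ll\|S(w_j)-S(u_j)\|_{L^1(Q)}\ll\eps ,
\]
and hence $\|G-G_{S_0}\|_2\ll\eps$. Now \eqref{key} and \eqref{weakdet} give
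\[
\lim_j\int\chi|F(w_j)|^2=8\cQ_\chi(G)=8\det S_0\int\chi+O(\eps)\geq4d|Q|-O(\eps).
\]
This contradicts \eqref{small} once $\eps$ is small in terms of $D$ and $d$. \qed

\section{Uniform approximation with bounded fourth moment}

In this section we prove Theorem \ref{thm-approx}. Let $L\geq10$ be a constant to be chosen, let $\Lm$ be large in terms of $L$, and put
\[
a=L^{-3},\qquad T=a^{2/3}\Lm^{1/3},\qquad b=a^{1/3}\Lm^{-1/3},\qquad\alpha=b/T .
\]
Then
\begin{equation}\label{scales}
Tb=a,\qquad\Lm b^2=T,\qquad\Lm b=\alpha^{-1},\qquad\Lm T=\alpha^{-2}.
\end{equation}
In Sections \ref{sec-beams} and \ref{sec-traces} implied constants do not depend on $L$ unless this is indicated, and $o(1)$ refers to $\Lm\to\infty$ with $L$ fixed.

Let $J=\{j:\Lm\leq\lm_j<2\Lm\}$ and $\cA=\{\xi\in\R^2:\Lm\leq|\xi|<2\Lm\}$. We write $\xi=\kappa e_\theta$, and give $M\times\cA$ the measure $\mathrm d\nu=(2\pi)^{-2}\mathrm dx\dd\xi$. Its total mass $n_0$ satisfies $|J|=(1+o(1))n_0$, by Weyl's law.

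\subsection{Beams}\label{sec-beams}
Call $(x,\xi)$ \emph{good} if $LR_\theta$ embeds at $x$. By Lemma \ref{lem-embed} the proportion of points that are not good is $O(L^2a)=O(1/L)$. Fix a real window $g\in C_c^\infty((-1,1)^2)$ with $\|g\|_2=1$, and put
\[
g_\theta(v)=a^{-1/2}g\left(v\cdot e_\theta/T,\ v\cdot e_\theta^\perp/b\right).
\]
For good $(x,\xi)$ define the beam $\Phi=\Phi_{x,\xi}\in C_c^\infty(M^\circ)$ by
\[
\Phi_{x,\xi}(x+v)=g_\theta(v)e^{i\xi\cdot v}\qquad(v\in R_\theta),
\]
and by zero elsewhere. It has norm one. At the other points put $\Phi_{x,\xi}=0$.

By \eqref{scales}, $(\Delta+\lm^2)\Phi$ is $\Lm/T$ times the beam with window
\begin{equation}\label{window}
\frac T\Lm(\lm^2-\kappa^2)g+2i\frac\kappa\Lm\,\partial_1g+\partial_2^2g+\frac1{T\Lm}\,\partial_1^2g .
\end{equation}
Taking $\lm=\kappa$ and using Parseval's identity, we get
\begin{equation}\label{spectral}
\sum_j(\lm_j-\kappa)^2|\la u_j,\Phi\ra|^2\ll T^{-2},
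\end{equation}
where the sum is over the whole basis.

Next let $\Pi$ be a product of $n$ beams or conjugates of beams, with directions $\theta_1,\dots,\theta_n$. Let $\zeta$ be the sum of their frequencies, those of the conjugates being taken with a minus sign. For a unit vector $e$ we have
\[
(-i\zeta\cdot e)^k\int_M\Pi=\int_M(\partial_e-i\zeta\cdot e)^k\,\Pi ,
\]
and on the right the derivatives fall only on the windows. Since $\Pi$ is supported in a set of area at most $4a$, it follows that
\begin{equation}\label{parts}
\Big|\int_M\Pi\Big|\ll_{k,n}a^{1-n/2}\Big(1+\frac{|\zeta\cdot e|}{\rho_e}\Big)^{-k},\qquad
\rho_e=\frac1T+\frac{\max_i|e\cdot e_{\theta_i}^\perp|}{b}.
\end{equation}

\begin{lemma}\label{lem-decay}
Let $\Phi'=\Phi_{x',\xi'}$, and put $\ell(\xi,\xi')=T|\kappa-\kappa'|+|\theta-\theta'|/\alpha$, where $|\theta-\theta'|\in[0,\pi]$ is the distance on the circle. For all $(x,\xi)$, all $r\geq0$ and all $k$,
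\[
\int_{\ell(\xi,\xi')\geq r}|\la\Phi,\Phi'\ra|\dd\nu(x',\xi')\ll_ka^{-1}(1+r)^{-k}.
\]
The same holds if the window varies with $\xi$ in a bounded subset of $C_c^\infty((-1,1)^2)$.
\end{lemma}

\begin{proof}
Put $s=|\theta-\theta'|/\alpha$. We have $|\xi-\xi'|\gg\Lm|\theta-\theta'|=s/b$. So \eqref{parts} with $e$ parallel to $\xi-\xi'$ gives $|\la\Phi,\Phi'\ra|\ll(1+s)^{-k}$. If $|\theta-\theta'|\leq\pi/2$, we also take for $e$ the bisector of $e_\theta$ and $e_{\theta'}$, and get the bound
\[
\Big(1+\frac{T|\kappa-\kappa'|}{1+s}\Big)^{-k}.
\]
If $|\theta-\theta'|>\pi/2$, then $T|\kappa-\kappa'|\leq\alpha^{-2}\ll s^2$. In both cases $|\la\Phi,\Phi'\ra|\ll(1+\ell)^{-k/2}$. The set of $\xi'$ with $\ell\leq r$ has area $O(r^2\Lm\alpha/T)=O(r^2/a)$, and $k$ is arbitrary, so the lemma follows.
\end{proof}

Define $W:L^2(M)\to L^2(\nu)$ by $Wf(x,\xi)=\la f,\Phi_{x,\xi}\ra$. The kernel of $WW^*$ is $\la\Phi',\Phi\ra$. So Schur's test and Lemma \ref{lem-decay} give
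\begin{equation}\label{schur}
\|W\|^2\ll a^{-1}=L^3 .
\end{equation}

\subsection{Two traces}\label{sec-traces}
We show that the positive operator $A=W^*W$ nearly fixes most eigenfunctions. This is a dimension count, and it requires no analysis of diffraction at $V$.

\begin{proposition}\label{prop-trace}
For $\Lm$ large, $\displaystyle\sum_{j\in J}\|u_j-Au_j\|_2^2\ll n_0/L$.
\end{proposition}

\begin{proof}
If $(x,\xi)$ is good and $\Lm+1\leq\kappa\leq2\Lm-1$, then \eqref{spectral} gives $\sum_{j\in J}|\la u_j,\Phi\ra|^2=1-O(T^{-2})$. On integrating we get
\begin{equation}\label{trace1}
\sum_{j\in J}\la Au_j,u_j\ra\geq(1-O(1/L))\,n_0 .
\end{equation}
We also have
\[
\sum_{j\in J}\|Au_j\|_2^2\leq\tr A^2=\iint|\la\Phi,\Phi'\ra|^2\dd\nu\dd\nu' .
\]
By Lemma \ref{lem-decay} with $k=4$, the range $\ell(\xi,\xi')\geq L/10$ contributes $O(n_0/L)$.

In the remaining range $R_{\theta'}\subset(2+L/10)R_\theta$. Suppose that both points are good and that the beams meet, say $x+v=x'+v'$ with $v\in R_\theta$ and $v'\in R_{\theta'}$. With $p=v-v'$ we have
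\[
p+R_{\theta'}\subset(5+L/5)R_\theta\subset LR_\theta .
\]
The maps $y\mapsto x+(p+y)$ and $y\mapsto x'+y$ are local translations on $R_{\theta'}$ which agree at $v'$, so they coincide. Thus $x'=x+p$, and both beams lie in the chart $x+LR_\theta$. Their inner product is therefore the same as in the plane. Extending the integration over $p$ to all of $\R^2$ and using Plancherel's theorem, we find
\begin{equation}\label{planar}
\int_M|\la\Phi,\Phi'\ra|^2\dd x'\leq\frac1{(2\pi)^2}\int_{\R^2}|\widehat{g_\theta}(\eta-\xi)|^2\,|\widehat{g_{\theta'}}(\eta-\xi')|^2\dd\eta ,
\end{equation}
where $\hat f(\eta)=\int f(v)e^{-i\eta\cdot v}\dd v$.

We claim that, uniformly in $\eta$,
\begin{equation}\label{frame}
\frac1{(2\pi)^2}\int_\cA|\widehat{g_{\theta'}}(\eta-\xi')|^2\dd\xi'\leq1+o(1).
\end{equation}
By rotation we may take $\eta=(r,0)$ with $r\geq0$. The integral is then
\[
a\iint\big|\hat g\big(T(r\cos\theta'-\kappa'),\,-br\sin\theta'\big)\big|^2\,\kappa'\dd\kappa'\dd\theta' .
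\]
Where $|\eta-\xi'|\geq\Lm^{1/2}$, the argument of $\hat g$ has length at least $a^{1/3}\Lm^{1/6}$, so this part contributes $o(1)$. Elsewhere $\theta'=o(1)$ and $\kappa'=(1+o(1))r\cos\theta'$. On this part we take the argument of $\hat g$ as the new variable. The substitution is injective and its Jacobian is $ar\cos\theta'$. Since $\int|\hat g|^2=(2\pi)^2$, this proves \eqref{frame}.

By \eqref{planar}, \eqref{frame} and $\|g_\theta\|_2=1$, the range $\ell<L/10$ contributes at most $(1+o(1))n_0$. Hence $\tr A^2\leq(1+O(1/L))n_0$. Expanding $\|u_j-Au_j\|_2^2$ and using \eqref{trace1} completes the proof.
\end{proof}

For $j\in J$ we keep only the beams of nearly the right frequency. Put
\[
\cA_j=\{\xi\in\cA:\ |\kappa-\lm_j|\leq L^2/T\},\qquad
w_j=\int_{M\times\cA_j}Wu_j(x,\xi)\,\Phi_{x,\xi}\dd\nu .
\]
All the beams are supported at distance at least $b$ from $V$, so $w_j\in C_c^\infty(M^\circ)$. By \eqref{schur} and \eqref{spectral},
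\[
\sum_{j\in J}\|Au_j-w_j\|_2^2\ll L^3\int\sum_{|\lm_j-\kappa|>L^2/T}|\la u_j,\Phi\ra|^2\dd\nu\ll n_0/L .
\]
Together with Proposition \ref{prop-trace} this gives
\begin{equation}\label{meansquare}
\sum_{j\in J}\|u_j-w_j\|_2^2\ll|J|/L .
\end{equation}
For $\lm=\lm_j$ and $\xi\in\cA_j$ the windows \eqref{window} lie in a bounded set depending only on $L$. So Lemma \ref{lem-decay} and Schur's test also give
\begin{equation}\label{quasi}
\|(\Delta+\lm_j^2)w_j\|_2\ll_L\Lm/T\ll_L\lm_j^{2/3}.
\end{equation}

\subsection{The fourth moment}

\begin{proposition}\label{prop-L4}
For all $j\in J$ we have $\|w_j\|_4\ll_L1$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $L$. By the triangle inequality it suffices to bound the part $w$ of $w_j$ coming from a sector $\cA'\subset\cA_j$ of opening $\pi/4$. Put
\[
f(\xi)=\int_M|Wu_j(x,\xi)|\dd x ,
\]
so that $\|f\|_2\ll1$ by \eqref{schur}. Then
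\begin{equation}\label{four}
\int_M|w|^4\ll\int_{(\cA')^4}K(\xi_1,\dots,\xi_4)\prod_{i=1}^4f(\xi_i)\dd\xi_i,
\end{equation}
where $K$ is the supremum of $\big|\int_M\Phi_1\Phi_2\overline{\Phi_3}\,\overline{\Phi_4}\big|$ over the centres of the beams $\Phi_i=\Phi_{x_i,\xi_i}$.

Write $\{\theta_1,\theta_2\}=\{\sigma\pm\alpha q\}$ and $\{\theta_3,\theta_4\}=\{\sigma'\pm\alpha q'\}$ with $q,q'\geq0$, and put $s=|\sigma-\sigma'|/\alpha$. The total frequency is
\[
\zeta=\xi_1+\xi_2-\xi_3-\xi_4=2\lm_j\big(\cos(\alpha q)\,e_\sigma-\cos(\alpha q')\,e_{\sigma'}\big)+O(1/T).
\]
Here $\alpha q,\alpha q'\leq\pi/8$ and $\alpha s\leq\pi/4$. Taking the components of $\zeta$ and using \eqref{scales}, we get
\[
s\ll1+b\,|\zeta\cdot e_\sigma^\perp|,\qquad|q-q'|(q+q')\ll1+s^2+T\,|\zeta\cdot e_\sigma| .
\]
If $q+q'\leq1+s$, then $|q-q'|\leq1+s$. Otherwise we divide the second inequality by $q+q'$. In both cases
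\[
1+s+|q-q'|\ \ll\ 1+b\,|\zeta\cdot e_\sigma^\perp|+\frac{T\,|\zeta\cdot e_\sigma|}{1+s+q+q'} .
\]
In \eqref{parts} we have $\rho_e\leq2/b$ for $e=e_\sigma^\perp$, and $\rho_e\leq(1+s+q+q')/T$ for $e=e_\sigma$. Therefore
\[
K\ll(1+s+|q-q'|)^{-4}.
\]

After possibly interchanging $\theta_3$ and $\theta_4$, both $|\theta_1-\theta_3|$ and $|\theta_2-\theta_4|$ are at most $\alpha(s+|q-q'|)$. With $h(\theta)=(1+|\theta|/\alpha)^{-2}$ this yields
\[
K\ll h(\theta_1-\theta_3)h(\theta_2-\theta_4)+h(\theta_1-\theta_4)h(\theta_2-\theta_3).
\]
Now $\int_{\cA'}h(\theta-\theta')\dd\xi'\ll\Lm\alpha/T\ll1$. So by \eqref{four} and Schur's test,
\[
\int_M|w|^4\ll\Big(\iint_{(\cA')^2}h(\theta-\theta')f(\xi)f(\xi')\dd\xi\dd\xi'\Big)^2\ll\|f\|_2^4\ll1 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm-approx}}
We may assume $\eps<1$. Take $L$ to be a large multiple of $\eps^{-3}$, and let $\Lm$ run over the large powers of $2$. By \eqref{meansquare}, at most $\eps|J|/4$ of the indices in $J$ have $\|u_j-w_j\|_2>\eps$. By Weyl's law these exceptions have upper density at most $\eps$. For the other indices, \eqref{approx} follows from Proposition \ref{prop-L4} and \eqref{quasi}. Finally we replace $w_j$ by its real part. \qed

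\section{Reflections and the limiting stress tensor}

From now on $\{u_j\}$ is an eigenbasis of a rational polygon $\Om$, extended to $M$ as in Section \ref{sec-unfold}. We use the following theorem of Marklof and Rudnick \cite[Theorem 1 and Remarks (ii), (iii)]{MR}. For either boundary condition there is a set $J_0$ of density one along which
\begin{equation}\label{MR}
\int_Au_j^2\to|A|/|\Om|\qquad\text{whenever $A\subset\Om$ and $|\partial A|=0$.}
\end{equation}

\subsection{Proof of Corollary \ref{cor-L1}}
For $k\geq1$ let $\eps_k=2^{-k-1}\delta$. By Theorem \ref{thm-approx} there is a set $J_k$ of lower density at least $1-\eps_k$ on which $u_j$ is within $\eps_k$, in $L^2$, of a function with $L^4$-norm at most $C_k$. Every $u_j$ lies in $H^1\subset L^4$. So after increasing $C_k$ we may add finitely many indices to $J_k$, and arrange that it omits at most $2\eps_kn$ of the first $n$ indices for every $n$. Then $\bigcap_{k\geq0}J_k$ has lower density at least $1-\delta$. On this set
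\[
\|u_j\|_{L^2(A)}\leq\eps_k+C_k|A|^{1/4}
\]
for every $k$ and every measurable $A\subset\Om$, so the $u_j^2$ are uniformly integrable. Approximating $A$ in measure by finite unions of rectangles now extends \eqref{MR} to all measurable $A$. Also $\int_{|u_j|>K}u_j^2\leq\frac12$ for some fixed $K$, and hence $\|u_j\|_1\geq1/2K$. \qed

\subsection{The limit is constant}

\begin{lemma}\label{lem-limit}
Every sequence in $J_0$ tending to infinity has a subsequence along which $S(u_j)$ converges weakly on $M$ to a constant matrix $S_0$. If $m\geq3$, then $S_0=I/(2|\Om|)$. If $m=2$ and the axes are chosen parallel to the sides, then
\[
S_0=|\Om|^{-1}\lim_j\ \lm_j^{-2}\operatorname{diag}\left(\|\partial_1u_j\|_{L^2(\Om)}^2,\ \|\partial_2u_j\|_{L^2(\Om)}^2\right).
\]
\end{lemma}

\begin{proof}
By \eqref{MR}, $u_j^2$ converges weakly on $M$ to the constant $1/|\Om|$. On $M^\circ$ we have
\[
\lm_j^{-2}|\nabla u_j|^2=u_j^2+\tfrac12\lm_j^{-2}\Delta(u_j^2),
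\]
and the total masses of $\lm_j^{-2}|\nabla u_j|^2$ and $u_j^2$ agree. So $\lm_j^{-2}|\nabla u_j|^2$ has the same weak limit on all of $M$.

It follows that a subsequence of $S(u_j)$ converges, as measures on $M$, to a bounded symmetric matrix field $S_0=(s_{ik})$. This field is divergence-free on $M^\circ$ and has constant trace $1/|\Om|$. These are the Cauchy--Riemann equations for $\frac12(s_{11}-s_{22})-is_{12}$. A bounded holomorphic function on $M^\circ$ extends to the compact Riemann surface $M$, so it is constant. Thus $S_0$ is constant, and
\[
S_0=\lim_j\frac1{|M|}\int_MS(u_j)=\lim_j\frac1{|M|}\sum_{\gamma\in\Gamma}\gamma\Big(\lm_j^{-2}\int_\Om\nabla u_j\otimes\nabla u_j\Big)\gamma^{-1}.
\]
If $m\geq3$, then $\Gamma$ contains a rotation other than $\pm I$, and a symmetric matrix commuting with it is scalar. If $m=2$, averaging over $\Gamma$ deletes the off-diagonal entries.
\end{proof}

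When $m=2$ we must discard the eigenfunctions that oscillate mainly along one axis.

\begin{lemma}\label{lem-axis}
Let $m=2$, $i\in\{1,2\}$ and $0<\eta<1$. The set of $j$ with $\|\partial_iu_j\|_{L^2(\Om)}\leq\eta\lm_j$ has upper density $O_\Om(\eta)$.
\end{lemma}

\begin{proof}
Take $i=1$. Cut $\Om$ into finitely many rectangles, and on each of them take the Neumann basis of products of cosines. Let $\Pi$ be the orthogonal projection onto the span of those products whose two frequencies are at most $2\eta\Lm$ and $2\Lm$ respectively. If $\lm_j\leq\Lm$ and $\|\partial_1u_j\|_2\leq\eta\lm_j$, then
\[
\|u_j-\Pi u_j\|_2^2\leq\frac{\|\partial_1u_j\|_2^2}{4\eta^2\Lm^2}+\frac{\|\partial_2u_j\|_2^2}{4\Lm^2}\leq\frac12 .
\]
By orthonormality the number of such $j$ is at most $2\tr\Pi\ll(\eta\Lm+1)\Lm$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Fix a disc $D\subset U$. By Lemmas \ref{lem-limit} and \ref{lem-axis} there are a $d>0$ and a set $J'\subset J_0$ of lower density at least $1-\delta/2$, such that every limit $S_0$ along $J'$ has $\det S_0\geq d$. Let $\eps=\eps(D,d)$ be given by Theorem \ref{thm-soft}. Apply Theorem \ref{thm-approx} with $\frac12\min(\eps,\delta)$, and let $J''$ be the set of $j\in J'$ for which it provides a function $w_j$. Then $J''$ has lower density at least $1-\delta$.

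We correct $w_j$ to an exact solution on $D$. Let $K_\lm(x)=\frac14Y_0(\lm|x|)$ be the real part of the outgoing fundamental solution of $\Delta+\lm^2$. For real $f$ supported in $D$ and $\lm\geq1$,
\[
\|K_\lm*f\|_{L^2(D)}\ll\lm^{-1}\|f\|_2,\qquad\|K_\lm*f\|_{L^\infty(D)}\ll\lm^{-1/2}\|f\|_2 .
\]
The first is the high-frequency bound for the free resolvent \cite[Appendix A]{Ag}. The second follows from $|K_\lm(x)|\ll(\lm|x|)^{-1/2}$. Take $f_j=\mathbf 1_D(\Delta+\lm_j^2)w_j$. By \eqref{approx} and H\"older's inequality, $K_{\lm_j}*f_j$ has norm $O(\lm_j^{-1/3})$ in $L^2(D)$ and $O(\lm_j^{-1/12})$ in $L^4(D)$. Hence the functions $w_j-K_{\lm_j}*f_j$ solve \eqref{helm} on $D$, and they satisfy condition (ii) of Theorem \ref{thm-soft} for large $j\in J''$.

Suppose that no $c>0$ works for all large $j\in J''$. Then there are $j_k\to\infty$ in $J''$ with
\[
\int_{1/k}^kN_U(u_{j_k},t)\dd t<\lm_{j_k}^2/k .
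\]
By Lemma \ref{lem-limit} a subsequence satisfies condition (i). Since $N_D\leq N_U$ for almost every $t$, this contradicts Theorem \ref{thm-soft}.

For the last assertion, the integral is over an interval of length less than $1/c$. So $N_U(u_j,t)\geq c^2\lm_j^2$ for some regular value $t$. \qed

\section{Examples}

\subsection{The square}
The Dirichlet eigenfunction $\sin kx\,\sin ly$ of $(0,\pi)^2$ has $\lm^2=k^2+l^2$ and exactly $kl$ local extrema. For each $c>0$, a positive proportion of the pairs $(k,l)$ satisfy $kl<c\lm^2$. So the constant in Theorem \ref{thm-main} must be allowed to depend on $\delta$. For $l=1$ the count has order $\lm$, and an exceptional set cannot be avoided in any superlinear bound.

\subsection{Flat tori}
A flat torus is a translation surface with a uniformly bounded eigenbasis of real plane waves. These satisfy condition (ii) of Theorem \ref{thm-soft} with $w_j=u_j$, and yet $N_D(u_j,t)=0$ for every disc $D$ and every $t$. Their limiting stress tensors have rank one. Thus condition (i) cannot be dropped, and Theorem \ref{thm-main}, unlike Theorem \ref{thm-approx}, does not extend to all translation surfaces.

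\subsection{Generic polygons}
Let $\mathcal P_n\subset\R^{2n}$ be the open set of simple $n$-gons with no angle equal to $\pi$. The rational polygons are dense in it, as one sees by slightly turning the lines that carry the sides. Fix a boundary condition and a positive function $\omega(j)\to\infty$.

\begin{proposition}
For $\Om$ in a dense $G_\delta$ subset of $\mathcal P_n$ and for every eigenbasis of $\Om$, the set of $j$ such that $u_j$ has at least $j/\omega(j)$ local extrema has upper density one.
\end{proposition}

\begin{proof}
Call $u_j$ \emph{rich} if there are at least $j/\omega(j)$ disjoint compact sets $K\subset\Om$ with $\max_Ku_j^2>\max_{\partial K}u_j^2$. Let $\mathcal O_k$ be the set of polygons for which there is an $r\geq k$ such that, in every eigenbasis, at least $(1-1/k)r$ of the first $r$ members are rich. The polygons in $\bigcap_k\mathcal O_k$ have the stated property. By Baire's theorem it suffices to show that $\mathcal O_k$ is open and contains the rational polygons.

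Let $\Om_i\to\Om$, and pull back the Dirichlet forms by piecewise affine maps tending to the identity. The min-max principle and interior estimates show that, along a subsequence, the first $r$ members of any eigenbases of the $\Om_i$ converge locally uniformly to the first $r$ members of an eigenbasis of $\Om$. Richness of a limit implies richness of the nearby terms. So $\mathcal O_k$ is open.

Suppose that a rational polygon is not in $\mathcal O_k$. Then for every $r\geq k$ it has an eigenbasis $\mathcal B_r$ in which more than $r/k$ of the first $r$ members are not rich. Choose $r_1<r_2<\cdots$ increasing rapidly. Form a new eigenbasis by using $\mathcal B_{r_i}$ on the eigenspaces that contain an index at most $r_i$ and were not used earlier. In this basis the members that are not rich have upper density at least $1/k$. This contradicts Theorem \ref{thm-main} with $\delta<1/k$.
\end{proof}

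\end{document}
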